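\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\textbf{Remark}}
\newtheorem{rems}[thm]{\textbf{Remarks}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\spt}{\operatorname{spt}}

\begin{document}

\title[Navier-Stokes flows for bounded data]{Global well-posedness and growth of two-dimensional Navier-Stokes flows for bounded data in half-planes and exterior domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The two-dimensional Navier-Stokes equations with the no-slip condition are shown to be globally well-posed for all bounded, and even all uniformly locally square integrable, initial data. The domain may be the half-plane, an exterior Lipschitz domain, or any Lipschitz epigraph with finitely many obstacles. The local energy grows at most polynomially in time. No uniform bound holds for the velocity: in each of these domains, and in the whole plane, there are solutions with arbitrarily small data whose sup-norm is unbounded as $t\to\infty$.
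\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the following problem in an unbounded domain $\Omega\subset\R^2$, for initial velocities that need not decay at infinity:
\begin{equation*}
\begin{aligned}
\partial_t u-\Delta u+u\cdot\nabla u+\nabla p=0,\quad \dv u&=0 &&\text{in }\Omega\times(0,\infty),\\
u&=0 &&\text{on }\partial\Omega\times(0,\infty),\\
u&=u_0 &&\text{on }\Omega\times\{t=0\}.
\end{aligned}\tag{1.1}
\end{equation*}
For data of finite energy the global theory is classical \cite{La}. Giga, Matsui and Sawada \cite{GMS} treated bounded data in the whole plane by the maximum principle for the vorticity. This tool is lost in the presence of a wall. Abe \cite{A} nevertheless obtained global solutions for $u_0\in L^\infty_\sigma\cap\dot H^1_0$, in exterior domains of class $C^3$ and in the half-plane, and pointed out that the problem for non-decaying data in the half-plane was open. Maremonti and Shimizu removed the condition on $\nabla u_0$ for smooth exterior domains \cite{MS1}. In the half-plane they replaced it by $\nabla u_0\in L^p$, $2<p<\infty$ \cite{MS2}. All these proofs subtract a known field from $u$ so as to leave a remainder of finite energy, and they use either a compact boundary or an integrability condition on the gradient. For merely bounded data in the half-plane, only local solvability seems to be known \cite{So}, \cite{MMP}. For flows in a strip, see \cite{AZ}.

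Our aim is to dispense with the condition on the gradient, the compactness of the boundary, and its smoothness. We assume throughout:
\begin{itemize}
\item[(D)] $\Omega$ is a domain with Lipschitz boundary which agrees, outside some disk, either with $\R^2$ or with $\{x_2>g(x_1)\}$ for a Lipschitz function $g$.
\end{itemize}
The Lipschitz constant is arbitrary. Thus (D) covers exterior domains, the half-plane, rough walls, and all sectors of opening less than $2\pi$.

Vector fields are extended by zero to $\R^2$. A field $w\in L^2_{\rm loc}(\R^2)$ is \emph{solenoidal} if it vanishes outside $\Omega$ and $\dv w=0$ in $\R^2$. Equivalently, $w=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$ for a \emph{stream function} $\psi$, by which we mean $\psi\in H^1_{\rm loc}(\R^2)$ with $\nabla\psi=0$ a.e.\ outside $\Omega$. A \emph{test field} is a compactly supported solenoidal field in $H^1(\R^2)$. We write $\|\cdot\|_E$ for the norm of $L^2(E)$, omit $E$ when $E=\R^2$, and set for a time interval $I$
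\begin{gather*}
|w|_R=\sup_x\|w\|_{B(x,R)},\qquad |w|_{R,I}=\sup_x\|w\|_{B(x,R)\times I},\\
X_R(w;I)=\sup_{t\in I}|w(t)|_R+|\nabla w|_{R,I}.
\end{gather*}
The gradient is taken in $\R^2$, so finiteness of $X_R$ includes the no-slip condition. Let $L^2_{{\rm ul},\sigma}$ be the space of solenoidal fields with $|w|_1<\infty$, and $L^\infty_\sigma$ the subspace of bounded ones.

A \emph{solution} of (1.1) is a solenoidal field $u=\nabla^\perp\psi\in C([0,\infty);L^2_{\rm loc})$ with $u(0)=u_0$ such that, for every $T>0$, $X_1(u;[0,T])<\infty$ and
\begin{gather*}
\int (u(t)-u(0))\cdot\xi\,dx=-\int_0^t\!\!\int G:\nabla\xi\,dx\,ds\quad\text{for all test fields $\xi$ and $t\le T$},\tag{1.2}\\
\sup_{t\le T}\,\inf_{c\in\R}\|\psi(t)-\psi(0)-c\|_{B(0,R)}=O(R^{3/2})\quad\text{as }R\to\infty.\tag{1.3}
\end{gather*}
Here $G=\nabla u-u\otimes u$. Our main result reads as follows.

\begin{thm}
Let $\Omega$ satisfy {\rm(D)}. For every $u_0\in L^2_{{\rm ul},\sigma}$, the problem {\rm(1.1)} has exactly one global solution $u$. It is bounded and continuous in $\R^2\times[\delta,T]$ for all $0<\delta<T$. If $u_0\in L^\infty_\sigma$, it is bounded in $\R^2\times(0,T]$.

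If $u_{0,m}$ is bounded in $L^2_{{\rm ul},\sigma}$ and tends to $u_0$ in $L^2_{\rm loc}$, the corresponding solutions tend to $u$ locally uniformly in $\R^2\times(0,\infty)$.
\end{thm}

\begin{rems}
(i) (The condition at infinity) Condition (1.3) says that the change of the stream function is $O(|x|^{1/2})$ on average. Some such condition is necessary. In the half-plane, the shear flow started from rest by the pressure $p=-x_1$ meets all the other requirements.

(ii) (Mild solutions) By the Poincar\'e inequality, (1.3) holds if $u-u_0\in C([0,T];L^2)$. This is the case for the mild solutions of \cite{A}, by Theorem 4.5 and Proposition 6.2 there. Hence they coincide with ours.
\end{rems}

We next ask how fast solutions can grow. In the whole plane, the bounds of \cite{GMS} and \cite{ST} were improved by Zelik \cite{Z}, whose argument was sharpened by Gallay \cite{G}. The mean energy on disks of radius $t^2$ stays bounded, and $\|u(t)\|_{L^\infty}=O(t)$. Their proof also uses the global vorticity bound, and we know of no earlier polynomial estimate for bounded data even outside a disk. Let $d(x)=\operatorname{dist}(x,\R^2\setminus\Omega)$.

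\begin{thm}
For $t\ge1$ and $\delta>0$, the solution of Theorem 1.1 satisfies
\begin{align*}
X_R(u;[0,t])&\le CR &&\text{for } R\ge t^{40},\tag{1.4}\\
|u(x,t)|&\le C_\delta\,t^{100} &&\text{for } d(x)\ge\delta,\tag{1.5}\\
\|u(t)\|_{L^\infty}&\le \exp(Ct^{160}).\tag{1.6}
\end{align*}
The constants depend only on $\Omega$, a bound for $|u_0|_1$ and, in {\rm(1.5)}, on $\delta$.
\end{thm}

One might hope for a bound on $\|u(t)\|_{L^\infty}$ independent of time. Gallay \cite[Section 1]{G} notes that no solution with unbounded sup-norm was known in the whole plane. We show that such solutions exist.

\begin{thm}
Let $\Omega$ satisfy {\rm(D)}, the case $\Omega=\R^2$ included, and let $\varepsilon>0$.

{\rm(i)} There is a smooth $u_0\in L^\infty_\sigma$ with $\|u_0\|_{L^\infty}\le\varepsilon$ and
\[
\limsup_{t\to\infty}\frac{\|u(t)\|_{L^\infty}}{\log t}>0 .
\]

{\rm(ii)} There is a smooth $u_0\in L^\infty_\sigma$, vanishing near $\partial\Omega$ and tending to zero at infinity, with $\|u_0\|_{L^\infty}+\|\nabla u_0\|\le\varepsilon$ and
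\[
\limsup_{t\to\infty}\frac{\|u(t)\|_{L^\infty}}{(\log t)^\beta}=\infty\quad\text{for all }\beta<\tfrac12 .
\]
\end{thm}

It is asked in \cite{A} whether the solutions constructed there approach stationary ones. By (ii), they need not do so in $L^\infty$. We do not determine the optimal rate of growth, and the exponents in Theorem 1.3 are not optimized. We also leave open whether (1.5) holds up to the boundary.

We outline the proofs. As in \cite{Z}, \cite{G}, we estimate the energy on disks of large radius $R$. Without a vorticity bound this estimate is critical. If the mean energy on such disks is at most $e$, it remains under control for a time of order $1/e$, however large $R$ is. The key observation is that, once the solution is controlled at one scale, the energy flux is negligible at a much larger scale. At that scale the mean energy is again bounded in terms of the \emph{initial} data, so the time step never shrinks. The main technical task is to estimate the work of the pressure, with no loss in $R$, along an infinite Lipschitz wall. We write this work as an area integral along the path $t\mapsto\psi(t)$, expand in Fourier series in time, and apply a bilinear estimate of Dahlberg.

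For Theorem 1.3 we show that the vorticity shed by the wall disturbs only a small proportion of a large disk, and that little energy can enter this part. For Theorem 1.4 we nest vortices like epicycles, with velocities that cancel initially and add up later.

Sections 2 and 3 contain the linear estimates. Theorems 1.1, 1.3 and 1.4 are proved in Sections 4, 5 and 6. Appendix A supplies the bilinear estimate used in Section 3.

\section{The stream function generated by a non-decaying stress}

Here we estimate the stream function of the Helmholtz projection of $\dv F$ when $F$ does not decay. The proof is by duality and rests on two auxiliary results, proved at the end of the section. Until Section 4, constants depend only on $\Omega$.

We call $(\Psi,F)$ a \emph{pair} if $\Psi$ is a stream function, $F$ is a matrix field, $|\nabla\Psi|_1+|F|_1<\infty$, and
\[
\int\nabla^\perp\Psi\cdot\xi=-\int F:\nabla\xi\ \text{ for all test fields }\xi,\qquad
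\inf_c\|\Psi-c\|_{B(0,R)}=O(R^{3/2}).
\]

\begin{thm}
There is $\kappa>2$ with the following property. Let
\[
N_{x,r}(F)^2=\int|F(y)|^2\Big(1+\frac{|y-x|}{r}\Big)^{-\kappa}dy .
\]
Then every pair satisfies, for all $x\in\R^2$ and $r>0$,
\[
\inf_c\|\Psi-c\|_{B(x,r)}^2\le Cr\,N_{x,r}(\nabla\Psi)\,N_{x,r}(F).\tag{2.1}
\]
\end{thm}

We first fix some geometric notation. Let $B_*=B(0,\ell)$ be the disk and $\Omega_\infty$ the plane or epigraph in (D). In the second case we take $0\in\partial\Omega_\infty$. A \emph{model domain} $\Omega'$ is $\R^2$ or a rotated epigraph with Lipschitz constant at most $L$. It has an open cone $\mathcal C$, with aperture depending only on $L$, such that $\overline{\Omega'}+\mathcal C\subset\Omega'$. A set is \emph{simple} if it is disjoint from $B_*$ or lies in a disk of radius $r_0$. We choose $L$ and $\ell$ large and $r_0\le\min\{1,\ell\}$ small. Then, on every simple set $E$, the domain $\Omega$ agrees with a model domain, and each stream function is constant on $E\setminus\Omega$.

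The annulus $A=\{s<|y-x|<4s\}$ is simple unless $\max\{r_0,|x|-\ell\}<4s<4(|x|+\ell)$. Given $(x,R)$, we can therefore choose $s\in[R,CR]$ for which it is simple, with $s=R$ if $4R\le r_0$. Put
\[
A'=\{3s/2\le|y-x|\le7s/2\},\qquad \phi(y)=\phi_0(|y-x|/s)^2,
\]
where $0\le\phi_0\le1$ is smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Let $c(\psi)$ be the mean of $\psi$ over $A$ if $A'\subset\Omega$, and its mean over $A\setminus\Omega$ otherwise. In the latter case $A\setminus\Omega$ fills a fixed proportion of $A$, by the cone property. Hence
\[
\|\psi-c(\psi)\|_A\le C\inf_c\|\psi-c\|_A\le CR\|\nabla\psi\|_A .\tag{2.2}
\]
If $\psi$ is a stream function, then $\psi-c(\psi)=0$ on $A'\setminus\Omega$. So
\[
\M\psi=\phi\,(\psi-c(\psi))
\]
is a stream function supported in $B(x,CR)$. We say that $A$, $\phi$, $c(\cdot)$ and $\M$ are \emph{attached to} $(x,R)$.

For a stream function $\zeta$ and $f\in L^2(\R^2)$, we write $\LL\zeta=f$ if $\int\nabla\zeta\cdot\nabla\eta=\int f\eta$ for all compactly supported stream functions $\eta$.

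\begin{prop}
There is $\alpha\in(1/2,1)$ such that the following holds. If $\nabla\zeta\in L^2$ and $\LL\zeta=f$, then for all $x$ and $r$,
\[
\|\nabla\zeta\|_{B(x,r)}^2\le Cr\|\nabla\zeta\|\,\|f\|.\tag{2.3}
\]
If moreover $f$ has mean zero, is supported in $B(x,r)$, and $\int f\zeta=\|\nabla\zeta\|^2$, then
\[
\|\nabla\zeta\|_{\R^2\setminus B(x,s)}\le C(r/s)^\alpha\|\nabla\zeta\|\quad\text{for }s\ge r.\tag{2.4}
\]
\end{prop}

\begin{lem}[Regularization]
Let $\zeta$ be a compactly supported stream function with $\LL\zeta=f$, and put $\Lambda=\|\nabla\zeta\|\,\|f\|$. For every $\delta>0$ there is a stream function $\zeta'$ with
\[
\|\nabla(\zeta-\zeta')\|+\delta\|\nabla^2\zeta'\|\le C(\delta\Lambda)^{1/2}.\tag{2.5}
\]
\end{lem}

\begin{proof}[Proof of Theorem 2.1]
First let $\zeta$ be as in Lemma 2.3 and supported in $B(x,s)$. Let $\M$ be attached to $(x,s)$, so that $\M\zeta=\zeta$. Then
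\[
\int\nabla\Psi\cdot\nabla\zeta=\int\nabla\Psi\cdot\nabla\M(\zeta-\zeta')-\int F:\nabla\nabla^\perp\M\zeta' .
\]
Since $\zeta=0$ on $A$, (2.2) gives $\|\nabla^2\M\zeta'\|\le\|\nabla^2\zeta'\|+Cs^{-1}\|\nabla(\zeta-\zeta')\|$. For $\delta\le s$ the integral is thus bounded by
\[
C\Lambda^{1/2}\big(\delta^{1/2}\|\nabla\Psi\|_{B(x,Cs)}+\delta^{-1/2}\|F\|_{B(x,Cs)}\big).
\]
For $\delta>s$ the same bound follows from (2.3). Optimizing in $\delta$, we get
\[
\Big|\int\nabla\Psi\cdot\nabla\zeta\Big|^2\le C\Lambda\,\|\nabla\Psi\|_{B(x,Cs)}\|F\|_{B(x,Cs)} .\tag{2.6}
\]

Now let $f$ have mean zero, support in $B(x,r)$, and $\|f\|=1$. The Riesz theorem gives a stream function $\zeta$ with $\|\nabla\zeta\|\le Cr$ such that $\int\nabla\zeta\cdot\nabla\eta=\int f\eta$ for all stream functions $\eta$ with $\nabla\eta\in L^2$. Let $A_k,\phi_k,c_k,\M_k$ be attached to $(x,2^kr)$, $k\ge0$. For any stream function $\eta$, integration by parts gives
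\begin{align*}
\int\nabla\M_k\zeta\cdot\nabla\eta
&=\int\nabla\zeta\cdot\nabla\M_k\eta
-\int\big(2\nabla\phi_k\cdot\nabla\zeta+(\zeta-c_k(\zeta))\Delta\phi_k\big)(\eta-c_k(\eta))\\
&=\int(f+f_k)\eta .
\end{align*}
Here $f_k$ has mean zero and is supported in $A_k$, and $\|f_k\|\le C2^{-k(1+\alpha)}$ by (2.2) and (2.4). As $\alpha>1/2$, the growth condition on $\Psi$ gives $\int f_k\Psi\to0$. Hence
\[
\int f\Psi=\sum_{k\ge0}\int\nabla\Psi\cdot\nabla\zeta_k,\qquad \zeta_0=\M_0\zeta,\quad \zeta_k=\M_k\zeta-\M_{k-1}\zeta .
\]
We have $\LL\zeta_0=f+f_0$ and $\LL\zeta_k=f_k-f_{k-1}$, while $\|\nabla\zeta_k\|\le C2^{-k\alpha}r$ by (2.4). By (2.6), the square of the $k$-th term is at most
\[
Cr\,2^{-k(1+2\alpha-\kappa)}N_{x,r}(\nabla\Psi)N_{x,r}(F).
\]
We choose $\kappa\in(2,1+2\alpha)$, sum in $k$, and take the supremum over $f$.
\end{proof}

\begin{proof}[Proof of Proposition 2.2]
We adapt the classical proof of Morrey decay in the plane. Call $s$ \emph{regular} if $\{s/2<|y-x|<2s\}$ is simple and the circle $S_s=\partial B(x,s)$ either lies in $\Omega$ or has an arc of angle $\beta$ outside $\Omega$. Here $\beta=\beta(L)\in(0,\pi)$ is small. For a model domain whose complement has distance $d'$ from $x$, this alternative holds unless $d'\le s\le Cd'$. So the irregular radii have $ds/s$-measure at most $C$.

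Let $\alpha=\pi/(2\pi-\beta)$ and $E(s)=\|\nabla\zeta\|^2_{B(x,s)}$. For regular $s$, let $c_s$ be the mean of $\zeta$ over the circle in the first case and over the arc in the second. Testing with radial cut-offs of $\zeta-c_s$ gives, for a.e.\ regular $s$,
\[
E(s)=\int_{S_s}(\zeta-c_s)\partial_n\zeta+\int_{B(x,s)}f(\zeta-c_s).\tag{2.7}
\]
Wirtinger's inequality $\|\zeta-c_s\|_{S_s}\le(s/\alpha)\|\partial_\tau\zeta\|_{S_s}$ bounds the modulus of the first term by $sE'(s)/(2\alpha)$. The second is at most $Cs\Lambda$, where $\Lambda=\|\nabla\zeta\|\|f\|$, by the Poincar\'e and trace inequalities. Put
\[
\mu(s)=\exp\Big(-2\alpha\int_r^s 1_{\{\sigma\text{ regular}\}}\frac{d\sigma}{\sigma}\Big)\le C(r/s)^{2\alpha}.
\]
Then $(\mu E)'\ge-C\Lambda\mu$ a.e. Since $2\alpha>1$, integration over $(r,\infty)$ gives (2.3).

Under the additional hypotheses, the last term of (2.7) equals $E(\infty)$ for $s>r$. So $\tilde E=E(\infty)-E$ satisfies $\tilde E\le-s\tilde E'/(2\alpha)$ at a.e.\ regular $s>r$. Thus $\tilde E(s)\le\mu(s)\tilde E(r)$, which gives (2.4).
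\end{proof}

\begin{proof}[Proof of Lemma 2.3]
We use translations into the domain, following Savar\'e \cite{Sa}. Let $\sigma=\max\{\delta,\ell\}$ and $D=B(0,10\sigma)$. Take $\chi_0$ equal to $0$ on $B(0,3\sigma)$ and to $1$ outside $B(0,4\sigma)$, with $|\nabla^k\chi_0|\le C\sigma^{-k}$. If $\delta\ge r_0/4$, put $J=0$. If $\delta<r_0/4$, complete $\chi_0$ to a fixed smooth partition of unity $\chi_0,\dots,\chi_J$, where $\chi_j$ for $j\ge1$ is supported in a disk of radius $r_0/4$ within $B(0,5\sigma)$.

The $\delta$-neighborhood $E_j$ of $\spt\chi_j$ is simple. Let $c_j$ be the value of $\zeta$ on $E_j\setminus\Omega$, or its mean over $D$ if that set is empty. In both cases $c_j$ is the mean of $\zeta$ over a fixed proportion of $D$. Together with (2.3), this gives
\[
\sigma^{-1}\|\zeta-c_j\|_D\le C\|\nabla\zeta\|_D\le C(\sigma\Lambda)^{1/2}.\tag{2.8}
\]
The functions $\zeta_j=\chi_j(\zeta-c_j)$ vanish outside $\Omega$, so $\zeta_*=\zeta-\sum\zeta_j$ is a stream function. If $\delta\ge r_0/4$, then $\|\nabla\zeta_*\|^2\le C\delta\Lambda$ by (2.8), and we omit $\zeta_*$ from $\zeta'$. Otherwise $\zeta_*=\sum c_j\chi_j$ satisfies $\|\nabla^2\zeta_*\|^2\le C\Lambda$, and we include it in $\zeta'$.

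It remains to regularize $\zeta_j$. In $\Omega$ we have $-\Delta\zeta_j=\chi_jf+f_j$, where $f_j$ is supported in $B(0,5\sigma)$ and $\|f_j\|\le C(\Lambda/\sigma)^{1/2}$. Let $h$ lie in the cone of the model domain for $E_j$, with $|h|<\delta$. Then $\eta=\zeta_j-\zeta_j(\cdot-h)$ has compact support and vanishes outside $\Omega$. Translation preserves the Dirichlet integral, so
\[
\|\nabla\eta\|^2=2\int\nabla\zeta_j\cdot\nabla\eta=2\int(\chi_jf+f_j)\eta
\le C\delta\big(\|f\|\|\nabla\zeta\|+\|f_j\|\|\nabla\zeta\|_D\big)\le C\delta\Lambda .
\]
Let $\rho$ be a mollifier at scale $\delta$, compactly supported in this set of vectors $h$. Since $\int\nabla\rho=0$, the last estimate shows that $\zeta_j'=\rho*\zeta_j$ approximates $\zeta_j$ as in (2.5). We sum over $j$.
\end{proof}

\begin{rem}
For $\delta<r_0/4$ this construction applies to any compactly supported stream function $\zeta$. It gives $\nabla^\perp\zeta'\in C^\infty_{c,\sigma}(\Omega)$ with $\|\nabla\zeta'\|_{L^\infty}\le C\|\nabla\zeta\|_{L^\infty}$. As $\delta\to0$, we have $\nabla\zeta'\to\nabla\zeta$ in $L^2$, and in $H^1$ if $\zeta\in H^2$. In particular, it suffices to require (1.2) for $\xi\in C^\infty_{c,\sigma}(\Omega)$.
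\end{rem}

\section{The local energy balance}

We now estimate the energy flux for the system $\partial_tw+\nabla p=\dv G$. The point is that the constant does not depend on the radius.

\begin{thm}
Let $I=[0,T]$. Let $w=\nabla^\perp\psi\in C(I;L^2_{\rm loc})$ be solenoidal and satisfy {\rm(1.2)} and {\rm(1.3)} with some matrix field $G$. Assume that $X_1(w;I)+|G|_{1,I}<\infty$. Let $\phi$ be attached to $(x,R)$, and put
\[
a=\sup_I|w|_R,\qquad b=R^{-1}T^{1/2}|G|_{R,I}.
\]
Then for $t\in I$,
\[
\Big|\frac12\int\phi\big(|w(t)|^2-|w(0)|^2\big)+\int_0^t\!\!\int\phi\,G:\nabla w\Big|\le C\big(ab+a^{3/2}b^{1/2}\big).\tag{3.1}
\]
\end{thm}

Write $N=N_{x,R}$ and
\[
k(\psi_1,\psi_2)=\int(\psi_2-c(\psi_2))\,\nabla\phi\cdot\nabla\psi_1 .
\]
The next estimate is proved in Appendix A.

\begin{lem}
Any two pairs $(\Psi_1,F_1)$ and $(\Psi_2,F_2)$ satisfy
\[
|k(\Psi_1,\Psi_2)|\le CR^{-1}\big(N(\nabla\Psi_1)+N(\nabla\Psi_2)\big)\big(N(F_1)+N(F_2)\big).
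\]
\end{lem}

\begin{proof}[Proof of Theorem 3.1]
We may take $t=T$ and $c(\psi(t))\equiv0$. Mollification in time preserves the hypotheses on a slightly shorter interval and does not increase $a$ or $b$. So we may assume that $\psi$ is smooth in time. The test field $\nabla^\perp\M\psi=\phi w+\psi\nabla^\perp\phi$ gives, by (2.2),
\[
\Big|\frac12\frac{d}{dt}\int\phi|w|^2+\int\phi\,G:\nabla w+k(\partial_t\psi,\psi)\Big|\le CR^{-1}\|G\|_A\|w\|_A .
\]
The time integral of the right side is at most $Cab$.

To treat $k$, write $\psi(t)=\psi(0)+(t/T)\Theta+\theta(t)$ with $\Theta=\psi(T)-\psi(0)$. Since $\theta(0)=\theta(T)=0$,
\[
\int_0^Tk(\partial_t\psi,\psi)\,dt=\frac1T\int_0^T\big(k(\Theta,\psi)-k(\theta,\Theta)\big)dt+\int_0^Tk(\partial_t\theta,\theta)\,dt .
\]
As $\kappa>2$, we have $N(w(t))\le Ca$ and $\int_IN(G)^2dt\le C|G|_{R,I}^2$. After an integration by parts in $k(\Theta,\psi)$, the first term is bounded by $CR^{-1}a\|\Theta\|_A$. This is at most $Ca^{3/2}b^{1/2}$, by (2.2) and Theorem 2.1 for the pair $(\Theta,\int_IG\,dt)$.

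For the second term we proceed as in Hurwitz's proof of the isoperimetric inequality. Let $\theta_n$ and $G_n$ be the Fourier coefficients on $I$, and $\lambda_n=2\pi n/T$. For $n\ne0$, the real and imaginary parts of $(\theta_n,G_n/(i\lambda_n))$ are pairs. Lemma 3.2 and Parseval's identity yield
\begin{align*}
\Big|\int_0^Tk(\partial_t\theta,\theta)\,dt\Big|
&\le T\sum_n|\lambda_n|\,|k(\theta_n,\bar\theta_n)|\le\frac{CT}{R}\sum_nN(\nabla\theta_n)N(G_n)\\
&\le\frac CR\Big(\int_IN(\nabla\theta)^2dt\Big)^{1/2}\Big(\int_IN(G)^2dt\Big)^{1/2}\le Cab .\qedhere
\end{align*}
\end{proof}

\section{Global solutions}

We derive bounds for finite energy solutions that do not involve the total energy, and then prove Theorem 1.1 by approximation.

For $u_0\in C^\infty_{c,\sigma}(\Omega)$, the classical theory \cite[Chapter 6]{La} gives a global solution with $u,\partial_tu\in C([0,T];L^2)\cap L^2(0,T;H^1)$ for all $T$. We call it a \emph{regular solution}. It satisfies (1.3), and $t\mapsto|u(t)|_R$ is continuous. We often use Ladyzhenskaya's inequality on a square $Q$ of side $r$:
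\[
\int_Q|w|^4\le C\int_Q|w|^2\int_Q\big(|\nabla w|^2+r^{-2}|w|^2\big).\tag{4.1}
\]

\subsection{Local energy bounds}

\begin{thm}
Every regular solution satisfies $X_1(u;[0,T])\le C$, where $C$ depends only on $\Omega$, $T$ and a bound for $|u_0|_1$.
\end{thm}

The proof rests on an estimate that involves two scales.

\begin{lem}
There are $c_1\le1\le C_1$, depending only on $\Omega$, with the following property. Let $u$ be a regular solution, $I=[t_0,t_0+T]$ and $r\le R$. If
\[
T\le c_1r^2\quad\text{and}\quad T\sup_I|u|_r^2\le c_1R^2,
\]
then $X_R(u;I)\le C_1|u(t_0)|_R$.
\end{lem}

\begin{proof}
Let $X=X_R(u;I)$ and $b=R^{-1}T^{1/2}(|\nabla u|_{R,I}+|u\otimes u|_{R,I})$. Summing (4.1) over squares gives $|u\otimes u|_{R,I}\le CX\sup_I|u|_r$. Hence $b\le Cc_1^{1/2}X$. For $G=\nabla u-u\otimes u$,
\[
\int\phi\,G:\nabla u=\int\phi|\nabla u|^2+\frac12\int|u|^2u\cdot\nabla\phi ,\tag{4.2}
\]
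and the time integral of the last term is bounded by $CXb$. So (3.1) gives $X^2\le C|u(t_0)|_R^2+Cc_1^{1/4}X^2$. We take $c_1$ small.
\end{proof}

Taking $r=R$ and arguing by continuity in time, we obtain
\[
|u(t_0)|_R\le KR,\quad T\le c_1\min\{R^2,(2C_1K)^{-2}\}\quad\Longrightarrow\quad X_R(u;I)\le C_1KR.\tag{4.3}
\]

\begin{proof}[Proof of Theorem 4.1]
Choose $M\ge1$, in terms of $|u_0|_1$, so that $|u_0|_R\le MR$ for $R\ge1$. Put $K=C_1M$, $\tau=c_1(2C_1K)^{-2}$ and $R_n=\sqrt{n!}$. It suffices to prove
\[
X_{R_n}(u;[0,n\tau])\le KR_n\quad\text{for all }n\ge0 .
\]
This is clear for $n=0$. If it holds for $n$, then (4.3) with $t_0=n\tau$ gives $|u|_{R_n}\le C_1KR_n$ on $[0,T]$, where $T=(n+1)\tau$. Now
\[
T\le c_1(n+1)/4\le c_1R_n^2,\qquad T(C_1KR_n)^2\le c_1R_{n+1}^2 .
\]
So Lemma 4.2 applies on the whole interval $[0,T]$, with $r=R_n$ and $R=R_{n+1}$. It gives $X_{R_{n+1}}(u;[0,T])\le C_1|u_0|_{R_{n+1}}\le KR_{n+1}$.
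\end{proof}

\subsection{Pointwise bounds}

One linear estimate will give both smoothing and uniqueness.

\begin{lem}
Let $w$ and $G$ be as in Theorem 3.1, with $w(0)=0$ and $G=\nabla w+F+H$. Assume that $|H|\le V|w|$ and $|V^2|_{R,I}\le K^2$ for some function $V$ and $K\ge1$. There is $C_2=C_2(\Omega)$ such that, if $T\le e^{-C_2K^4}R^2$, then
\[
X_R(w;I)\le e^{C_2K^4}|F|_{R,I}.
\]
\end{lem}

\begin{proof}
Let $Y=X_R(w;I)$, $f=|F|_{R,I}$ and $\vartheta=T/R^2\le1$. By (4.1), $|G|_{R,I}\le CK(Y+f)$. So the right side of (3.1) is at most $CK\vartheta^{1/4}(Y+f)^2$. Put $\varphi=\phi^{1/2}$ and $v(t)=\|V(t)\|_{L^4(\spt\phi)}$. Ladyzhenskaya's inequality for $\varphi w$ gives
\begin{align*}
\int\phi\,(|F|+V|w|)|\nabla w|
&\le\big(\|\varphi F\|+v\|\varphi w\|_{L^4}\big)\|\varphi\nabla w\|\\
&\le\tfrac12\|\varphi\nabla w\|^2+C\big(\|\varphi F\|^2+v^4\|\varphi w\|^2+R^{-2}Y^2\big).
\end{align*}
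We have $\int_Iv^4\le CK^4$. Applying Gronwall's lemma for fixed $x$ and then taking the supremum over $x$, we find
\[
Y^2\le e^{CK^4}\big(f^2+\vartheta^{1/4}(Y+f)^2\big).
\]
The assertion follows for large $C_2$.
\end{proof}

\begin{prop}
There are $C_3$ and $\gamma>0$, depending only on $\Omega$, with the following property. Let $u$ be a regular solution, $R\le r_0/4$, $K\ge1$ and $T=e^{-C_3K^4}R^2\le t$. If $a=X_R(u;[t-T,t])\le K$, then
\[
\|u(t)\|_{L^\infty}+R^\gamma[u(t)]_{C^\gamma}+R|\partial_tu(t)|_R\le e^{CK^4}a/R.\tag{4.4}
\]
\end{prop}

\begin{proof}
On $I=[t-T,t]$, the field $w(s)=(s-t+T)\partial_su(s)$ satisfies the hypotheses of Lemma 4.3 with
\[
F=\nabla u-u\otimes u,\qquad H=-u\otimes w-w\otimes u,
\]
and with $CK$ in place of $K$. We choose $C_3$ large enough for that lemma to apply, and such that $e^{-C_3}\le c_1$. Then $X_R(w;I)\le e^{CK^4}a$. Since $T\partial_tu(t)=w(t)$ and $T\nabla u(t)=\int_I(\nabla u+\nabla w)\,ds$, we obtain at time $t$
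\[
R^{-1}|u|_R+|\nabla u|_R+R|\partial_tu|_R+R^{2/3}\sup_x\|f\|_{L^{3/2}(B(x,R))}\le m:=e^{CK^4}a/R .
\]
Here $f=-\partial_tu-u\cdot\nabla u$, and its bound follows from the other three by the embedding $H^1\subset L^6$.

We apply hole filling \cite{W} to the stationary equation $\int\nabla u:\nabla\xi=\int f\cdot\xi$. For $s\le R/4$, let $\phi$ be attached to $(x,s)$ and take $\xi=\nabla^\perp(\phi(\psi-P))$, with $P$ chosen as follows.
\begin{itemize}
\item If $A'\not\subset\Omega$, let $P=c(\psi)$. Then $\psi-P$ and $u$ vanish on a fixed proportion of $A$.
\item If $A'\subset\Omega$, then $\spt\phi\subset\Omega$ by the cone property. Let $P$ be the affine function for which $\psi-P$ and its gradient have mean zero on $A$.
\end{itemize}
In both cases $\xi$ is a test field, $\nabla\xi=\nabla u$ on $B(x,2s)$, and $\|\nabla\xi\|_A\le C\|\nabla u\|_A$. Also $\|\xi\|_{L^3}\le Cs^{2/3}\|\nabla\xi\|$. Thus $E(s)=\|\nabla u\|^2_{B(x,s)}$ satisfies
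\[
E(s)\le C\big(E(4s)-E(s)\big)+C(s/R)^{2/3}m^2 .
\]
Iteration gives $E(s)\le C(s/R)^{2\gamma}m^2$ for all $x$. Morrey's Dirichlet growth theorem yields (4.4).
\end{proof}

\subsection{Existence and uniqueness}

\begin{proof}[Proof of Theorem 1.1]
The difference of two solutions $u^1,u^2$ with the same data satisfies the hypotheses of Lemma 4.3 with $F=0$ and $V=|u^1|+|u^2|$. Applying the lemma on consecutive intervals of equal length proves uniqueness.

Let $u_0=\nabla^\perp\psi_0$, and let $\M_m$ be attached to $(0,m)$. The field $\nabla^\perp\M_m\psi_0$ equals $u_0$ on $B(0,m)$. On unit disks in the annulus, the $L^2$-norm of $\psi_0-c(\psi_0)$ is at most $Cm|u_0|_1$. If $u_0$ is bounded, its sup-norm there is at most $Cm\|u_0\|_{L^\infty}$. With Remark 2.4, we obtain $u_{0,m}\in C^\infty_{c,\sigma}(\Omega)$ such that
\[
u_{0,m}\to u_0\text{ in }L^2_{\rm loc},\qquad |u_{0,m}|_1\le C|u_0|_1,\qquad \|u_{0,m}\|_{L^\infty}\le C\|u_0\|_{L^\infty}.
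\]
Let $u_m=\nabla^\perp\psi_m$ be the regular solutions. Theorem 4.1 bounds $X_1(u_m;[0,T])$. Proposition 4.4, with $R=r_0/4$ and $K$ large, bounds the left side of (4.4) for $\delta\le t\le T$. Hence a subsequence converges locally uniformly for $t>0$, and the limit $u$ satisfies the same bounds and (1.2).

By Theorem 2.1, (3.1) and (4.2), for $R\ge1$, $t\le T$ and $\phi$ attached to $(0,R)$,
\begin{align*}
\inf_c\|\psi_m(t)-\psi_m(0)-c\|_{B(0,R)}^2&\le C_TR^3t^{1/2},\\
\int\phi|u_m(t)|^2&\le\int\phi|u_{0,m}|^2+C_{R,T}\,t^{1/4}.
\end{align*}
Both inequalities pass to the limit. The first gives (1.3), and shows that $u(t)\to u_0$ weakly in $L^2_{\rm loc}$ as $t\to0$. The second makes this convergence strong. So $u$ is a solution.

All these bounds depend on the data only through $|u_0|_1$. The same compactness argument, together with uniqueness, therefore proves the last assertion of the theorem.

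Finally let $u_0$ be bounded. Then $|u_{0,m}|_R\le MR$ for all $R>0$, with $M=C\|u_0\|_{L^\infty}$. For small $t$, define $R$ by $t=e^{-C_3}R^2$. By (4.3), $X_R(u_m;[0,t])\le C_1MR\le1$. Then (4.4) with $K=1$ gives $\|u_m(t)\|_{L^\infty}\le CM$.
\end{proof}

\section{Polynomial growth of the local energy}

This section is devoted to Theorem 1.3. Constants may now depend on a bound for $|u_0|_1$. By approximation it suffices to treat regular solutions.

The vorticity $\omega=\curl u$ solves $\partial_t\omega+u\cdot\nabla\omega=\Delta\omega$ in $\Omega$. By Section 4, $u$ is bounded for $1/2\le t\le1$. The local maximum estimate for this equation then bounds $\omega(1)$ on $\{d\ge1\}$. For the proof of (1.4) we restart at time $1$, and so assume
\[
\|u_0\|_{L^\infty}\le M,\qquad|\omega(0)|\le M\ \text{ on }\{d\ge1\}.
\]
Let $T$ be large, and put
\[
\lambda=T^8,\qquad r=T^{14},\qquad R=T^{40}.
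\]

\begin{thm}
Let $I=[0,T']$ with $T'\le T$. If
\[
\sup_I|u|_r\le T^{-1}R,\tag{5.1}
\]
then $\sup_I|u|_r\le CT^{-3/2}R$.
\end{thm}

We assume (5.1) from now on. All time integrals are over $I$ unless indicated, and $G=\nabla u-u\otimes u$. Lemma 4.2 gives
\[
X_R(u;I)\le CR,\qquad \iint_{B(x,R)}|G|\le CTR^2.\tag{5.2}
\]
Let $\rho_s$ be a radial mollifier supported in $B(0,s)$. Let $P_s$ be the Newtonian potential of $\delta_0-\rho_s$. It is supported in $B(0,s)$, satisfies $|\nabla P_s(y)|\le C/|y|$, and convolution with $\nabla^2P_s$ is bounded on $L^2$ uniformly in $s$. Moreover $\psi-\rho_s*\psi=P_s*\omega$.

We call a point $z\in r\mathbb Z^2$ \emph{good} if $d(z)\ge10r$ and
\[
\iint_{B(z,2r)}\big(|\nabla u|^2+|u|^4\big)\le T^{-7}r^4=T^{21}r^2.\tag{5.3}
\]
We call it \emph{bad} if it is not good and $B(z,r)$ meets $\Omega$.

\begin{lem}
Every disk of radius $R$ contains at most $CT^{-3}(R/r)^2$ bad points.
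\end{lem}

\begin{proof}
Write $B_k=B(x,kR)$. For $1\le s\le R$, the $s$-neighborhood of $\partial\Omega$ has area at most $CsR$ in $B_2$. So we need only consider $z\in B_1$ with $d(z)\ge3T^{-3}R$.

\emph{Step 1: the excess vorticity.} The function $\theta=(|\omega|-M)_+$ is a subsolution of the vorticity equation and vanishes initially on $\{d\ge1\}$. Hence, for $0\le\eta\in C_c^\infty(\{d>1\})$,
\[
\sup_I\int\eta\,\theta\le\iint\big(|u||\nabla\eta|+|\Delta\eta|\big)\theta.\tag{5.4}
\]
Take $\eta$ supported in $B_3$, equal to $1$ on $S=B_2\cap\{d\ge T^{-3}R\}$, and with $|\nabla\eta|+|\Delta\eta|\le CT^3/R$. By (5.2), the right side is at most $CT^{7/2}R$. So $\iint_S\theta\le CT^5R$.

\emph{Step 2: the averaged velocity.} Let $\mathbb P$ be the Helmholtz projection of the whole plane, and put
\[
U(t)=\rho_\lambda*\mathbb P\dv\int_0^t1_{B_4}G\,ds,\qquad
\Gamma=(\lambda+|\cdot|)^{-3}*\int_I1_{B_4}|G|\,ds .
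\]
Then $|U(t)|\le C\Gamma$ and $\int\Gamma\le CTR^2/\lambda$. The field $\rho_\lambda*(u(t)-u_0)-U(t)$ is free of divergence and curl in $B_3\cap\{d>\lambda\}$, hence harmonic there. Its norm in $L^1(B_3)$ is at most $CR^2$. By the mean value property, it is bounded by $CT^6$ on $B_2\cap\{d\ge2T^{-3}R\}$. Since $u-\rho_\lambda*u=\nabla^\perp P_\lambda*\omega$, on this set we have
\[
|u|\le C(T^8+\Gamma+J),\qquad J=\big(|\cdot|^{-1}1_{B(0,\lambda)}\big)*\theta .\tag{5.5}
\]

\emph{Step 3: typical points are good.} Write $D_k=B(z,kr)$. By Chebyshev's inequality, all but $CT^{-3}(R/r)^2$ of the points under consideration satisfy
\begin{gather*}
\iint_{D_9}|u|^2\le T^4r^2,\qquad\iint_{D_9}|\nabla u|^2\le T^3r^2,\\
\int_{D_9}\Gamma\le\frac{T^4r^2}{\lambda},\qquad\iint_{D_9}\theta\le\frac{T^8r^2}{R}=T^{-4}.
\end{gather*}
We show that such a point is good. The values of $\Gamma$ at points within distance $\lambda$ are comparable. So $\Gamma\le CT^4r^2\lambda^{-3}=CT^8$ on $D_8$, and $|u|\le C(T^8+J)$ there by (5.5). The Hardy-Littlewood-Sobolev and H\"older inequalities give
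\[
\|J\|_{L^4(D_k)}^2\le C\|\theta\|^2_{L^{4/3}(D_{k+1})}\le C\|\theta\|_{L^1(D_{k+1})}\|\theta\|_{D_{k+1}}.\tag{5.6}
\]
Let $\mu_k=\sup_I\|\theta\|_{L^1(D_k)}$. From (5.4) and the Cauchy-Schwarz inequality,
\[
\mu_5\le Cr^{-1}\cdot T^2r\cdot T^{3/2}r\le CT^{18}.
\]
A second use of (5.4), now with (5.6), gives
\[
\mu_3\le\frac Cr\iint_{D_4}(T^8+J)\theta\le\frac Cr\Big(T^4+(T^{-4}\mu_5)^{1/2}T^{3/2}r\Big)\le CT^{17/2}.
\]
Finally $|u|^4\le C(T^{16}|u|^2+J^4)$ on $D_2$, so
\[
\iint_{D_2}|u|^4\le C\big(T^{20}r^2+\mu_3^2\,T^3r^2\big)\le CT^{20}r^2 .
\]
This proves (5.3) for large $T$.
\end{proof}

\begin{proof}[Proof of Theorem 5.1]
We subtract from $u$ the large scales of the data, and the small scales of the solution near good points.

\emph{Step 1: the decomposition.} Let $\{\chi_z\}$ be a partition of unity with $0\le\chi_z\in C_c^\infty(B(z,r))$ and $|\nabla^k\chi_z|\le Cr^{-k}$. We require $\chi_z\ge1/C$ on the square $Q_z$ of side $r$ centered at $z$. Put
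\[
\chi=\sum_{z\text{ good}}\chi_z,\qquad q=\psi-\rho_r*\psi=P_r*\omega .
\]
Normalize $\psi(0)$ to vanish at a boundary point, so that $|\psi(0)|\le C(1+d)$. Let
\[
v=\rho_r*\nabla^\perp\big(\min\{1,(d/r-2)_+\}\,\psi(0)\big),
\]
or simply $v=\rho_r*u_0$ if $\Omega=\R^2$. This field is solenoidal and independent of time. It satisfies $|v|+r|\nabla v|\le C$ and equals $\rho_r*u_0$ where $d\ge4r$. We set
\[
w=u-v-\nabla^\perp(\chi q),\qquad Y=\sup_I|w|_R,\qquad Z=\sup_x\iint_{B(x,R)}(1-\chi)|\nabla u|^2 .
\]
Theorem 3.1 applies to $w$, with the stress $G_w$ defined by
\[
G_w:\nabla\xi=G:\nabla\xi-\chi\,\partial_tq\,\curl\xi .
\]
We write
\[
\nabla w=(1-\chi)\nabla u-\nabla v+E_1,\qquad\curl w=(1-\chi)\Delta q+E_2 ,
\]
where $E_1$ vanishes outside $\spt\chi$. Let $z$ be good, $D=B(z,r)$ and $D'=B(z,2r)$. On $D$ we have $\partial_tq=P_r*\curl\dv G$. Thus
\begin{equation*}
\begin{gathered}
\|\partial_tq\|_D\le C\|G\|_{D'},\qquad r^{-1}\|q\|_D+\|\nabla q\|_D\le C\|u\|_{D'},\\
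\|E_1\|_D+\|E_2\|_D\le C(1+r^{-1}\|u\|_{D'}).
\end{gathered}\tag{5.7}
\end{equation*}

\emph{Step 2: the size of the stress.} Let $b=R^{-1}T^{1/2}(|\nabla u|_{R,I}+|u\otimes u|_{R,I})$. By (5.7), the right side of (3.1) for $w$ is at most $C(Yb+Y^{3/2}b^{1/2})$. To bound $\iint_{Q_z}|u|^4$, we use (5.3) if $z$ is good. If $z$ is bad, we use (4.1), (5.1), and the fact that $1-\chi\ge1/C$ on $Q_z$. This gives
\[
b^2\le\frac{CT}{R^2}\Big(R^2+T^{-7}r^2R^2+\frac{R^2}{T^2}\big(Z+Tr^{-2}R^2\big)\Big)\le C\big(T^{-1}Z+T^{-3}R^2\big).\tag{5.8}
\]

\emph{Step 3: the energy of $w$.} Let $\phi$ be attached to $(x,R)$, and put $h=\phi\chi(1-\chi)\ge0$. Integration by parts gives
\begin{align*}
\int\phi\,G_w:\nabla w={}&\int\phi(1-\chi)|\nabla u|^2+\frac12\frac d{dt}\int h|\nabla q|^2\\
&-\int\phi\,G:\nabla v+\frac12\int(1-\chi)|u|^2u\cdot\nabla\phi\\
&+\int\Big(\phi\,G:E_1-\phi\chi\,\partial_tq\,E_2+\partial_tq\,\nabla h\cdot\nabla q-\tfrac12\phi|u|^2u\cdot\nabla\chi\Big).
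\end{align*}
The last integrand is supported near good points. By (5.7), (5.3) and (5.2), its space-time integral is bounded by
\begin{align*}
&C\sum_{z}\int_I\big(\|\nabla u\|_{D'}+\|u\otimes u\|_{D'}\big)\big(1+r^{-1}\|u\|_{D'}\big)dt\\
&\qquad\le C(T^{-7}r^2R^2)^{1/2}(Tr^{-2}R^2)^{1/2}=CT^{-3}R^2,
\end{align*}
where the sum is over good $z\in B(x,CR)$. The same bound covers the part of the term with $\nabla\phi$ that comes from $\spt\chi$. Outside $\spt\chi$ we have $u=w+v$, so the rest of that term contributes at most $C(Yb+TR)$. The term with $\nabla v$ contributes at most $CTR^2/r$.

At $t=0$, the function $|w|^2+\chi(1-\chi)|\nabla q|^2$ is bounded by $C$, and it vanishes outside the disks $B(z,r)$ with $z$ bad. By Lemma 5.2, its integral against $\phi$ is at most $CT^{-3}R^2$. Hence (3.1) gives
\[
Y^2+Z\le C\big(T^{-3}R^2+Yb+Y^{3/2}b^{1/2}\big)\le\tfrac12Y^2+C\big(T^{-3}R^2+b^2\big).
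\]
By (5.8), we conclude that $Y^2+Z\le CT^{-3}R^2$ for large $T$.

\emph{Step 4: return to $u$.} For good $z$ we have $\|\Delta(\chi_zq)\|\le C\|\omega\|_{D'}$. So, by (5.7) and (5.3),
\[
\|\nabla(\chi_zq)(t)\|^2\le Cr^2+2\int_I\|\chi_z\partial_tq\|\,\|\Delta(\chi_zq)\|\,dt\le Cr^4 .
\]
Therefore $|u|_r\le Y+Cr^2\le CT^{-3/2}R$.
\end{proof}

\begin{proof}[Proof of Theorem 1.3]
For large $T$, (5.1) holds strictly at time zero. By Theorem 5.1 and continuity, it holds on $[0,T]$, and so does (5.2). This gives (1.4) for large $t$ and $R=t^{40}$. Bounded times are covered by Theorem 4.1, and larger radii by a covering argument. In particular $X_1(u;[0,t])\le a:=Ct^{40}$. Proposition 4.4 now gives (1.6).

For (1.5), let $\delta\le1$, $d(x)\ge\delta$, and let $Q\subset B(x,\delta)\times(t-1,t]$ be a cylinder. Let $\eta$ be a cut-off function vanishing near its parabolic boundary. A non-negative subsolution $\theta$ of the vorticity equation satisfies
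\[
\sup_s\|\eta\theta\|^2+\iint|\nabla(\eta\theta)|^2\le C_\eta\big(\|\theta\|_Q+\|u\|_{L^4(Q)}\|\eta\theta\|_{L^4(Q)}\big)\|\theta\|_Q .
\]
The left side controls $\|\eta\theta\|_{L^4(Q)}^2$, and $\|u\|_{L^4(Q)}\le Ca$. So the left side is at most $C_\eta a^2\|\theta\|_Q^2$. Taking $\theta=|\omega|$ bounds the $L^4$-norm of $\omega$ on a smaller cylinder by $C_\delta a^2$. Taking next $\theta=\omega^2$ gives $\|\omega(t)\|_{L^4(B(x,\delta/4))}\le C_\delta a^{5/2}$. The interior estimate for the div-curl system yields $|u(x,t)|\le C_\delta a^{5/2}$, which is (1.5).
\end{proof}

\section{Unbounded solutions}

We turn to Theorem 1.4. Placing compactly supported radial vortices in regions where a flow moves rigidly is a known way to build Euler flows; see Crouseilles and Faou \cite{CF}, and \cite{EPT}, \cite{EFR}. We nest such vortices and tune their phases. We then superpose distant copies, a device familiar from \cite{BL}.

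\begin{lem}
Let $n$ be large and $\nu=10^{-4n}$. There are smooth fields $U$ and $F$ on $\R^2\times[0,1]$, supported in $\{|x|\le3\}$, and a smooth function $P$, such that
\[
\partial_tU+U\cdot\nabla U-\nu\Delta U+\nabla P=F,\qquad\dv U=0,
\]
and, with $C$ independent of $n$,
\begin{gather*}
\|U(0)\|_{L^\infty}\le C,\qquad\|\nabla U(0)\|^2\le Cn,\qquad\|U(\pi/4)\|_{L^\infty}\ge n,\\
\|\nabla U(t)\|_{L^\infty}\le C3^n,\qquad\|F(t)\|\le C\exp(-4^n).
\end{gather*}
\end{lem}

\begin{proof}[Proof of Theorem 1.4]
Let $v$ be a regular solution, $0<a\le1$ and $\lambda=1/(a\nu)$. By (D), there are arbitrarily distant points $x_0$ with $B(x_0,4\lambda)\subset\Omega$. The field
\[
\tilde U(x,t)=aU\big((x-x_0)/\lambda,\,at/\lambda\big)
\]
solves (1.1) with a force $\tilde F$. With $t_*=\pi10^{4n}/(4a^2)$, we have
\[
\int_0^{t_*}\|\nabla\tilde U\|_{L^\infty}dt\le C3^n,\qquad\int_0^{t_*}\|\tilde F\|\,dt\le Ca\lambda\exp(-4^n).
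\]
Let $u$ be the regular solution with data $v(0)+\tilde U(0)$, and put $w=u-v-\tilde U$. The energy estimate and Ladyzhenskaya's inequality give
\[
\frac{d}{dt}\|w\|^2\le C\big(\|\nabla v\|^2+\|\nabla\tilde U\|_{L^\infty}\big)\|w\|^2+2\|\tilde F\|\|w\|+C\|v\otimes\tilde U\|^2 .
\]
We have $\int_0^\infty\|\nabla v\|^2dt\le\|v(0)\|^2$. The integral of the last term over $(0,t_*)$ tends to zero as $|x_0|\to\infty$. Hence
\[
\limsup_{|x_0|\to\infty}\|u(t_*)-\tilde U(t_*)\|_{B(x_0,4\lambda)}\le C_v\,a\lambda\exp(C3^n-4^n).
\]
On the other hand, $|\tilde U(t_*)|\ge a(n-C)$ on a disk of radius $3^{-n}\lambda$. So there is $n(v)$ such that, for $n\ge n(v)$, any $a\in(0,1]$ and all sufficiently distant $x_0$,
\[
\|u(t_*)\|_{L^\infty}>an/2.\tag{6.1}
\]
By the last assertion of Theorem 1.1, (6.1) persists for all data, bounded by a given constant, that agree with $v(0)+\tilde U(0)$ on a large enough disk.

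We start from $v=0$ and repeat this step, with parameters $a_k$ and $n_k\ge2^{k^2}$. Each new vortex is placed outside $B(0,k)$, the earlier supports, and all the disks fixed before. Let $u_0$ be the sum of all the initial vortices. It is smooth, and
\[
\|u_0\|_{L^\infty}\le C\sup_ka_k,\qquad\|\nabla u_0\|^2\le C\sum_ka_k^2n_k .
\]
Its solution satisfies $\|u(t_k)\|_{L^\infty}>a_kn_k/2$ at $t_k=\pi10^{4n_k}/(4a_k^2)$. For (i) we take $a_k=\varepsilon'$, and for (ii) we take $a_k=\varepsilon'2^{-k}n_k^{-1/2}$, with $\varepsilon'$ small. In both cases $\log t_k\le10n_k$ for large $k$. Since $2^k\le n_k^{1/k}$, both assertions follow.
\end{proof}

\begin{proof}[Proof of Lemma 6.1]
Identify $\R^2$ with $\mathbb C$. Let $V(z)=i\eta(|z|^2)z$, where $\eta$ is real, equal to $1$ on $[0,4]$ and to $0$ on $[9,\infty)$. We take $\eta$ in the Gevrey class of order two, so that $\|\nabla^kV\|_{L^\infty}\le C^{k+1}(k!)^2$. With $K=4^n$, put
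\[
V_s=\sum_{k=0}^K\frac{s^k}{k!}\Delta^kV,\qquad\text{so that}\quad(\partial_s-\Delta)V_s=-\frac{s^K}{K!}\Delta^{K+1}V .
\]
Each $V_s$ is a radial vortex, equal to $iz$ for $|z|\le2$ and to $0$ for $|z|\ge3$. We have $\|\Delta^kV\|_{W^{1,\infty}}\le(Ck^4)^k$ for $k\ge1$, and $9^n\nu K^4=(0.2304)^n\to0$. So for large $n$ and $0\le s\le9^n\nu$,
\[
\|V_s\|_{W^{1,\infty}}\le C,\qquad9^n\nu\,\|(\partial_s-\Delta)V_s\|_{L^\infty}\le Ce^{-K}.\tag{6.2}
\]
Let $z_0=0$ and $z_{j+1}(t)=z_j(t)+3^{-j}e^{i(-3)^jt}$. Let $\sigma_0=1$ and $\sigma_j=\frac43(-1)^j$ for $j\ge1$, so that $\sum_{k\le j}3^k\sigma_k=(-3)^j$. Define
\[
U=\sum_{j=0}^{n-1}U_j,\qquad U_j(z,t)=\sigma_jV_{9^j\nu t}\big(3^j(z-z_j(t))\big).
\]
The disks $D_j=\{|z-z_j|\le2\cdot3^{-j}\}$ are nested, and $U_{j+1}$ is supported in $D_j$. By induction,
\[
U_0+\dots+U_j=\dot z_j+i(-3)^j(z-z_j)=\dot z_{j+1}+i(-3)^j(z-z_{j+1})\quad\text{on }D_j.\tag{6.3}
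\]
The function $\curl U_j$ is radial about $z_j$, and its gradient is supported in the annulus $2\le3^j|z-z_j|\le3$. There the later terms vanish, and by (6.3) the field $U-\dot z_j$ is tangent to circles about $z_j$. Hence $(U-\dot z_j)\cdot\nabla\curl U_j=0$ everywhere. It follows that $(\partial_t+U\cdot\nabla-\nu\Delta)\curl U=\curl F$, where
\[
F=\sum_j\sigma_j9^j\nu\,\big[(\partial_s-\Delta)V_s\big]_{s=9^j\nu t}\big(3^j(z-z_j)\big).
\]
This gives the equation for $U$. The bounds for $F$ and $\|\nabla U\|_{L^\infty}$ follow from (6.2).

Next we have
\[
\dot z_j(t)=i\sum_{k<j}(-1)^ke^{i(-3)^kt},
\]
so $|\dot z_j(0)|\le1$. By (6.3), at $t=0$ we get $|U|\le C$ and $|\nabla U|\le C3^j$ on $\spt U_j\setminus\spt U_{j+1}$, where $U_n=0$. This set has area at most $C9^{-j}$. The two bounds for $U(0)$ follow.

Finally, $(-3)^k$ is congruent to $1$ modulo $8$ for even $k$, and to $5$ for odd $k$. So every term of the last sum equals $e^{i\pi/4}$ at $t=\pi/4$. By (6.3), $|U(z_n,\pi/4)|=|\dot z_n(\pi/4)|=n$.
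\end{proof}

\appendix

\section{A bilinear estimate}

We prove Lemma 3.2, using the following results of Dahlberg. Let $D$ be a bounded Lipschitz domain, $d_D$ the distance to $\partial D$, and $v^*$ the nontangential maximal function of $v$. For $h$ harmonic near $\overline D$ and a smooth vector field $v$,
\begin{gather*}
\Big|\int_D\nabla h\cdot v\Big|\le C\|h\|_{\partial D}\Big(\|v^*\|^2_{\partial D}+\int_Dd_D|\nabla v|^2\Big)^{1/2},\\
\|h^*\|_{\partial D}^2+\int_Dd_D|\nabla h|^2\le C\|h\|^2_{\partial D}.
\end{gather*}
The constants depend only on the Lipschitz character and the size of $D$. For the first estimate see \cite{D2}, \cite{Sh}, and for the second see \cite{D1}. Taking $v=h_2a$, we obtain for two such harmonic functions and a smooth vector field $a$
\[
\Big|\int_Dh_2\,a\cdot\nabla h_1\Big|\le C\|a\|_{C^1}\|h_1\|_{\partial D}\|h_2\|_{\partial D}.\tag{A.1}
\]

\begin{proof}[Proof of Lemma 3.2]
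Normalize $c(\Psi_i)=0$, so that $\Psi_i=0$ on $A'\setminus\Omega$. Put
\[
m=\sum_i\|\nabla\Psi_i\|_A,\qquad g=R^{-1}\sum_i\|F_i\|_A,\qquad q=R^{-1}\sum_i\|\Psi_i\|_A\le Cm .
\]
By (2.2) and Theorem 2.1, it suffices to prove
\[
|k(\Psi_1,\Psi_2)|\le C(mg+q^2).\tag{A.2}
\]
We use only that $\Omega$ agrees with a model domain on $A$, and that $\Delta\Psi_i=\curl\dv F_i$ in $\Omega\cap A$. So we may rescale to $R=1$. We may also assume $m>0$ and, after increasing $g$ slightly, $g>0$. Let $\delta=g/m$. If $\delta\ge1/4$, then $|k|\le Cm^2\le Cmg$.

Let $\delta<1/4$. The function $\Phi_i=\Delta^{-1}\curl\dv(1_AF_i)$, defined by Riesz transforms, satisfies $\|\Phi_i\|\le Cg$. The difference $\Psi_i-\Phi_i$ is harmonic in $\Omega\cap A$. Let $\rho$ be a mollifier at scale $\delta$, compactly supported in $(-\mathcal C)\cap B(0,\delta)$. Then $h_i=\rho*(\Psi_i-\Phi_i)$ is harmonic near $\overline\Omega\cap A'$, and $e_i=\Psi_i-h_i$ satisfies
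\[
\|e_i\|_{A'}\le C(\delta m+g)\le Cg,\qquad\|\nabla e_i\|_{A'}\le C(m+g/\delta)\le Cm .
\]
By a partition of unity, $\nabla\phi$ is a sum of boundedly many smooth fields $a$ with small supports. For each $a$ whose support meets $\Omega$, choose $D$ with $\Omega\cap\spt a\subset D\subset\Omega\cap A'$. We take for $D$ a disk or the part of a rectangle above the graph, with size and Lipschitz character controlled by $L$.

On the graph, $\Psi_i=0$. By averaging over the dimensions of the disk or rectangle, we can therefore arrange that $\|\Psi_i\|_{\partial D}\le Cq$ for $i=1,2$. The trace inequality gives $\|e_i\|^2_{\partial D}\le Cg(g+m)\le Cmg$. Hence
\[
\|h_i\|_{\partial D}^2\le C(mg+q^2).
\]
Since $\Psi_2a$ vanishes on $\partial D$,
\[
\int_D\Psi_2\,a\cdot\nabla\Psi_1=\int_Dh_2\,a\cdot\nabla h_1+\int_De_2\,a\cdot\nabla h_1-\int_De_1\dv(\Psi_2a).
\]
The last two terms are bounded by $Cmg$, and (A.1) applies to the first. Summing over $a$ gives (A.2).
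\end{proof}

\end{document}
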